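\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\mathrm{Scal}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

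\begin{document}

\title{Quantitative Stratification and the\\ Total Curvature of Alexandrov Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an $n$-dimensional Alexandrov space with curvature $\geq -1$ and empty boundary, and let $v_r(x)=1-\Vol(B_r(x))/\omega_nr^n$. On a smooth manifold, $v_r/r^2$ converges to a multiple of the scalar curvature. We prove that $\int_{B_1(p)}|v_r|\leq Cr^2$, where $C$ depends only on $n$ and on a lower bound for $\Vol(B_1(p))$. Thus the metric-measure curvature of Kapovitch, Lytchak and Petrunin is locally finite in every dimension. This was known for $n=2$, while for general $n$ the known rate was $o(r)$. The exponent is sharp, and the same estimate holds for the normalized Gromov--Hausdorff distance from $B_r(x)$ to a Euclidean ball. As applications, we bound the total angle defect of the codimension two singular set, and the Liouville measure of the geodesics that stop minimizing before time $r$. The proof combines quantitative stratification, in the manner of \cite{CHN,CN}, with a Bochner argument on a smoothing of $X$ at a single scale.
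\end{abstract}

{\small\tableofcontents}

\section{Introduction and main results}

This paper concerns the total curvature of Alexandrov spaces with curvature bounded below \cite{BGP}. For an $n$-dimensional space $X$ we write $\Vol=\cH^n$ and consider the deviation of the volume of balls from its Euclidean value,
\begin{equation}
v_r(x)=1-\frac{\Vol(B_r(x))}{\omega_nr^n}\, .
\end{equation}
On a Riemannian manifold, $v_r=\Sc\cdot r^2/(6(n+2))+o(r^2)$. Kapovitch, Lytchak and Petrunin \cite{KLP} therefore say that $X$ has \emph{locally finite mm-curvature} if the signed measures
\begin{equation}\label{e:mm}
r^{-2}v_r\,\Vol
\end{equation}
stay locally bounded as $r\to0$. Their weak limits then play the role of a scalar curvature measure. It is proved in \cite{KLP} that Alexandrov surfaces without boundary have this property, and the problem is left open in higher dimensions. We solve it here.

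Our approach follows the scheme by which Cheeger, Haslhofer and Naber \cite{CHN} obtain integral curvature bounds for the mean curvature flow, and which originates in \cite{CN}. A monotone quantity can drop only by a bounded total amount over all scales (\emph{quantitative differentiation}). Nearby points where it hardly drops force translational symmetries (\emph{cone-splitting}). These two facts control the set where a \emph{regularity scale} is small, and one integrates the curvature over the rest. In our setting the monotone quantity is the Bishop--Gromov ratio, and there are two new difficulties. First, $X$ need not be smooth below the regularity scale, where singular points can still be dense. Second, we need the critical exponent, at which the sum over scales diverges logarithmically.

Our first result, Theorem \ref{t:reg}, deals with the first difficulty. It bounds the total curvature of an almost Euclidean ball, measured at any smaller scale, linearly by the distance of that ball from a flat one. To prove it we replace $X$ at scale $r$ by a smooth metric. This metric has no useful lower curvature bound, but the smoothed distance functions remain almost semiconcave. The Bochner formula expresses the Ricci curvature in the direction of such a function by a quadratic form in its Hessian. Adding the distance function from an opposite point increases this form, up to small errors, and makes the gradient small. So the total curvature is bounded by a small multiple of itself, plus linear terms.

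Our main result, Theorem \ref{t:main}, is the global estimate. By cone-splitting, at a scale where the volume ratio hardly drops along the singular set, $X$ looks like the product of $\R^{n-2}$ with a two-dimensional cone. Such a product is flat away from its edge. We show that the error is \emph{linear} in the drop, up to a term that can be absorbed. Quantitative differentiation then removes the logarithm.

\subsection{Basic notions and the structure of Alexandrov spaces}

Throughout, $X$ is a complete Alexandrov space of dimension $n\geq2$ with empty boundary and curvature $\geq-\kappa$, where $\kappa>0$. In the global statements $\kappa=1$; other values arise by rescaling. We write $d_q=d(q,\cdot)$, and $T_r$ denotes the $r$-tubular neighborhood. Let $V_\kappa(r)$ be the volume of an $r$-ball in the model space of curvature $-\kappa$. By the Bishop--Gromov inequality, the ratio
\begin{equation}
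\vartheta_r(x)=\Vol(B_r(x))/V_\kappa(r)\leq 1
\end{equation}
is nonincreasing in $r$. Its limit $\vartheta_0(x)$ equals $1$ exactly at the \emph{regular} points, those with tangent cone $\R^n$. The remaining points form the singular set $\cS$, which has dimension at most $n-2$ \cite{BGP,OS}. At $\cH^{n-2}$-almost every point of $\cS$ the tangent cone is the product of $\R^{n-2}$ with a cone of total angle $2\pi\vartheta_0$. The quantitative singular sets are
\begin{equation}
\cS_{\eta,r}=\{x\in X:\ \vartheta_r(x)\leq1-\eta\}\, ,\qquad\text{so that}\qquad \cS=\bigcup_{\eta>0}\bigcap_{r>0}\cS_{\eta,r}\, .
\end{equation}

\subsection{Quantitative curvature estimates}

\begin{definition}
A \emph{$\delta$-chart} on $B_r(x)$, where $\delta\geq\kappa r^2$, is a Borel map $\phi:B_r(x)\to\R^n$ with $\phi(x)=0$ such that
$$
\big||\phi(y)-\phi(z)|-d(y,z)\big|\leq\delta r\qquad (y,z\in B_r(x))
$$
and every point of $B_r(0)$ lies within $\delta r$ of the image. The \emph{flatness} $\delta(x,r)$ is the infimum of all $\delta$ for which such a chart exists.
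\end{definition}

The flatness is positive, continuous and scale invariant, and $d_{GH}(B_r(x),B_r(0))\leq Cr\delta(x,r)$. Restricting a chart gives
\begin{equation}\label{e:restrict}
\delta(y,s)\leq C\,\frac rs\,\delta(x,r)\qquad\text{if }\ d(x,y)+s\leq r\, .
\end{equation}

\begin{definition}
A ball $B_s(x)$ is \emph{$\eps$-regular} if $\kappa s^2\leq\eps$ and there is a $(1+\eps)$-bi-Lipschitz map from $B_s(x)$ onto an open subset of $\R^n$.
\end{definition}

\begin{theorem}[$\eps$-regularity]\label{t:reg}
There are $\eps_0,c>0$ and $C<\infty$, depending only on $n$, such that every $\eps_0$-regular ball $B_s(x)$ satisfies
\begin{equation}
\fint_{B_{cs}(x)}\delta(y,t)\,d\Vol(y)\leq C\Big(\frac ts\Big)^2\delta(x,s)\qquad(0<t\leq cs)\, .
\end{equation}
\end{theorem}

\begin{theorem}\label{t:main}
For all $n\geq2$ and $\nu>0$ there is $C=C(n,\nu)<\infty$ with the following property. If $X$ is an $n$-dimensional Alexandrov space with curvature $\geq-1$ and empty boundary, and $\Vol(B_1(p))\geq\nu$, then
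\begin{equation}\label{e:main}
\int_{B_1(p)}\big(|v_r(x)|+\delta(x,r)\big)\,d\Vol(x)\leq Cr^2\qquad(0<r\leq1)\, .
\end{equation}
In particular, every Alexandrov space without boundary has locally finite mm-curvature.
\end{theorem}

\begin{remark}
The round sphere shows that the exponent is sharp. For a half-space, and for the product of $\R^{n-1}$ with a circle of length $r$, the integral is at least $cr$. So neither the assumption on the boundary nor the dependence on $\nu$ can be dropped. We do not prove that the weak limit of (\ref{e:mm}) is unique.
\end{remark}

The theorem gives volume estimates for the quantitative singular sets with explicit dependence on $\eta$.

\begin{corollary}\label{c:sing}
Under the assumptions of Theorem \ref{t:main}, for $0<r\leq 1$ we have
\begin{equation}\label{e:layer}
\int_0^1\Vol\big(T_r(\cS_{\eta,r})\cap B_1(p)\big)\,d\eta\leq Cr^2\, .
\end{equation}
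In particular $\Vol(T_r(\cS_{\eta,r})\cap B_1(p))\leq C\eta^{-1}r^2$. Moreover, the total angle defect is bounded:
\begin{equation}\label{e:angle}
\int_{\cS\cap B_1(p)}(1-\vartheta_0)\,d\cH^{n-2}\leq C\, .
\end{equation}
\end{corollary}

For a unit tangent vector $\xi$ at a regular point, let $\mathrm{cut}(\xi)$ be the supremum of the lengths of minimizing geodesics with initial direction $\xi$, or $0$ if there is none. The Liouville measure is obtained by integrating the round measures of the unit tangent spheres against $\Vol$.

\begin{corollary}\label{c:geo}
Under the assumptions of Theorem \ref{t:main}, the unit vectors over $B_1(p)$ with $\mathrm{cut}(\xi)<r$ have Liouville measure at most $Cr^2$. Hence $1/\mathrm{cut}$ is locally in $L^q$ for all $q<2$.
\end{corollary}

\subsection{Relationship with other works on the curvature of Alexandrov spaces}

Kapovitch, Lytchak and Petrunin \cite{KLP} proved the local bound $\int|v_r|=O(r)$ in all dimensions. They also showed that the improvement to $o(r)$ implies the almost everywhere existence of the geodesic flow. Bru\`e, Mondino and Semola \cite{BMS} established this improvement, in the larger class of noncollapsed RCD spaces without boundary. To our knowledge this was the best rate available for general Alexandrov spaces of dimension $n\geq3$.

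For smooth manifolds with sectional curvature $\geq-1$, Petrunin \cite{P2} proved $\int_{B_1}\Sc\leq C(n)$, with no volume assumption. The idea of playing the Bochner formula against semiconcavity comes from that work. Lebedeva and Petrunin \cite{LP} constructed a measure-valued curvature tensor on noncollapsed limits of such manifolds. These results need smooth approximations with a lower curvature bound, which a general Alexandrov space does not have. Smoothings at one scale, with curvature bounded linearly by the flatness, were constructed for general metric spaces in \cite{FIKLN}. We use an explicit local variant.

Li and Naber \cite{LN} proved sharp packing estimates for the quantitative strata, with constants depending on $\eta$ in an unspecified way. We use these estimates in Section \ref{s:global}. They conjectured that the $\cH^k$-measure of the $k$-th stratum is at most $C(n)\eta^{1-(n-k)}$. Estimate (\ref{e:angle}) gives the case $k=n-2$ in summable form, but with a constant that also depends on $\nu$. Finally, summing curvature along the top stratum, against the drop of a monotone quantity and a packing measure, is the strategy of Jiang and Naber \cite{JN} for manifolds with bounded Ricci curvature.

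\section{Preliminaries}

Until Section \ref{s:global}, constants $c,C$ depend only on $n$ unless indicated otherwise. When we say that a ball $B_s(y)$ lies in $B_r(x)$, we mean $d(x,y)+s\leq r$. A ball lying in an $\eps$-regular ball is $\eps$-regular and has flatness at most $C\eps$. We will often use that a map from a Euclidean ball to $\R^n$ with small additive distortion is uniformly close to an isometry.

\subsection{Comparison geometry}

We recall some facts from \cite{BGP,OS,P1}, for radii with $\kappa t^2\leq100$. Regular points have full measure. At a regular point $y$, choose a Borel map $\log_y:X\to\R^n$ assigning to $z$ the initial velocity of a minimizing geodesic $[0,1]\to X$ from $y$ to $z$. Hinge comparison gives
\begin{equation}\label{e:hinge}
d(z,w)\leq(1+C\kappa t^2)\,|\log_yz-\log_yw|\qquad(z,w\in B_t(y))\, .
\end{equation}
Squaring and integrating, we get the inequality of Lang--Schroeder and Sturm \cite{LS,St}: for probability measures $\lambda$ on $B_t(y)$,
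\begin{equation}\label{e:var}
\iint d^2\,d\lambda\,d\lambda\leq2\int d_y^2\,d\lambda+C\kappa t^4\, .
\end{equation}
By continuity, this also holds at singular points $y$. The gradient exponential map at a regular point $y$ is a left inverse of $\log_y$. It maps $B_t(0)$ onto $B_t(y)$ and is $(1+C\kappa t^2)$-Lipschitz there.

The function $f_q=\frac12d_q^2$ satisfies $f_q''\leq1+C\kappa t^2$ along unit speed geodesics in $B_t(q)$, and $\nabla f_q(y)=-\log_yq$ almost everywhere. We use the strainer theorem in the following form.

\begin{theorem}[{\cite[Thm.~9.4]{BGP}}]\label{t:strainer}
For every $\eps>0$ there is $\sigma=\sigma(\eps,n)>0$ such that the following holds. If $\phi$ is a $\sigma$-chart on $B_{2t}(x)$ and $|\phi(q_i)-te_i|\leq2\sigma t$, then $(d_{q_1},\dots,d_{q_n})$ is a $(1+\eps)$-bi-Lipschitz map from $B_{\sigma t}(x)$ onto an open subset of $\R^n$.
\end{theorem}

Under noncollapsed convergence the volume measures converge \cite{BGP}, and by Perelman's stability theorem \cite{Ka} the limit again has empty boundary.

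\subsection{The monotone quantity}

For $s<t$ we denote the drop of the volume ratio by
$$
\cW_{s,t}(q)=\vartheta_s(q)-\vartheta_t(q)\geq0\, .
$$
Alexandrov spaces satisfy the Riemannian curvature-dimension condition \cite{P3,ZZ}. Two consequences will be used. First, a nonnegatively curved space in which $t^{-n}\Vol(B_t(q))$ is constant is a metric cone with vertex $q$ \cite{DG}. Second, by Laplacian comparison \cite{Gi}, the distribution $\fm_q=n-\Delta f_q$, given on compactly supported Lipschitz functions by
$$
\fm_q(\psi)=\int\big(n\psi+\langle\nabla\psi,\nabla f_q\rangle\big)\,d\Vol\, ,
$$
is a Radon measure with $\fm_q\geq-C\kappa d_q^2\,\Vol$. Its mass is controlled by the drop:
\begin{equation}\label{e:mass}
|\fm_q|(B_t(q))\leq Ct^n\big(\cW_{t,2t}(q)+\kappa t^2\big)\qquad(\kappa t^2\leq1)\, .
\end{equation}
To see this, let $\psi=\zeta(d_q/t)$, where $\zeta\geq0$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. With $Z(s)=n\zeta(s)+s\zeta'(s)$ we have $\fm_q(\psi)=-\int_1^2Z'(s)\Vol(B_{st}(q))\,ds$. Since $\int_1^2Z'(s)s^nds=0$, this is bounded by the right side of (\ref{e:mass}). The lower bound for $\fm_q$ then gives the claim.

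\subsection{Two known estimates}

\begin{theorem}[Finiteness of the mm-boundary \cite{KLP}]\label{t:KLP}
For every compact $K\subset X$ we have $\limsup_{r\to0}r^{-1}\int_K|v_r|\,d\Vol<\infty$.
\end{theorem}

A ball $B_r(x)$ is called \emph{$(k,\eps)$-splitting} if its Gromov--Hausdorff distance from an $r$-ball in some metric product $\R^k\times Z$ is at most $\eps r$.

\begin{theorem}[Packing estimate \cite{LN}]\label{t:LN}
For every $\eps>0$ there are $\beta(n,\eps)>0$ and $C(n,\eps)<\infty$ such that the following holds in every $n$-dimensional Alexandrov space with curvature $\geq-1$. If the balls $B_{r_i}(x_i)$ are disjoint, $x_i\in B_1(p)$, $r_i\leq1$, and no $B_{\beta r_i}(x_i)$ is $(n-1,\eps)$-splitting, then $\sum r_i^{n-2}\leq C$.
\end{theorem}

\subsection{Flatness and volume}

Flatness and volume deviation control each other linearly. Related linear estimates appear in \cite{KLP,BMS}.

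\begin{lemma}[Linear Rigidity]\label{l:lin}
There is $A_0=A_0(n)\geq100$ such that:
\begin{enumerate}
\item[(a)] If $\kappa r^2\leq1$, then $\delta(x,r/50)\leq C(1-\vartheta_r(x)+\kappa r^2)$.
\item[(b)] If $\phi$ is a $\delta$-chart on $B_{A_0r}(x)$ with $\delta\leq1$, then $1-\vartheta_r(x)\leq C\delta$. Moreover, every Lipschitz function $\psi$ supported in $B_r(0)$ satisfies
$$
\Big|\int\psi\circ\phi\,d\Vol-\int_{\R^n}\psi\Big|\leq C\delta r^{n+1}\Lip\psi\, .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $r=1$.

(a) By continuity we may assume that $x$ is regular. Put $\beta=1-\vartheta_1(x)+\kappa$. Let $E:B_1(0)\to B_1(x)$ be the gradient exponential map, which is onto and $\Lambda$-Lipschitz with $\Lambda=1+C\kappa$. For a Borel set $Z$ we have $\Vol(B_1(x)\setminus Z)\leq\Lambda^n(\omega_n-|E^{-1}Z|)$, and so $|E^{-1}Z|\leq\Vol(Z)+C\beta$. Take $Z=B_{\Lambda t}(Ea)$ with $|a|<\frac13$ and $t<\frac23$. Then $E^{-1}Z\supset B_t(a)$ and $\Vol(Z)\leq\omega_nt^n+C\kappa$. Hence
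$$
\big|\{b:\ \Lambda^{-1}d(Ea,Eb)<t\leq|a-b|\}\big|\leq C\beta\, .
$$
Integrating in $t$, we see that $G(a,b)=|a-b|^2-\Lambda^{-2}d^2(Ea,Eb)\geq0$ satisfies
\begin{equation}\label{e:G}
\int_{B_{1/3}(0)}G(a,b)\,db\leq C\beta\qquad\text{for every }a\in B_{1/3}(0)\, .
\end{equation}
Given $a,b\in B_{1/12}(0)$, let $\lambda$ be the mean of the Dirac mass at $b$ and the uniform probability measure on $B_{1/12}(2a-b)$. Its barycenter is $a$, so $\iint|z-w|^2d\lambda d\lambda=2\int|z-a|^2d\lambda$. Subtracting (\ref{e:var}) for $E_*\lambda$ and $y=Ea$, and using (\ref{e:G}) and $G(b,b)=0$, we obtain
$$
G(a,b)\leq2\int G(a,\cdot)\,d\lambda\leq\iint G\,d\lambda\,d\lambda+C\kappa\leq C\beta\, .
$$
Finally, for $a\neq b$ in $B_{1/50}(0)$, let $b'$ be the point on the ray from $a$ through $b$ with $|b'-a|=\frac1{20}$. Then
$$
d(Ea,Eb)\geq d(Ea,Eb')-d(Eb,Eb')\geq|a-b|-C\beta\, .
$$
Thus $E$ has distortion at most $C\beta$ on $B_{1/50}(0)$, and $\log_x$ is a $C\beta$-chart on $B_{1/50}(x)$.

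(b) We may assume that $\delta$ is small. Choose $q_{\pm i}$ with $|\phi(q_{\pm i})\mp e_i|\leq C\delta$. Put $u_i=\frac12(f_{q_{-i}}-f_{q_i})$, and let $F$ be the mean of the $2n$ functions $f_{q_{\pm i}}$. On $B_{10}(x)$ we have
$$
u=\phi+O(\delta)\, ,\qquad 2F=|\phi|^2+1+O(\delta)\, .
$$
Let $y\in B_5(x)$ be a regular point at which all $f_{q_{\pm i}}$ are differentiable. Choose $z$ with $d(y,z)=1+O(\delta)$ and $|\phi(z)|=|\phi(y)|+1+O(\delta)$. Semiconcavity gives $F(z)-F(y)\leq|\nabla F(y)|+\frac12+C\delta$, that is, $|\nabla F(y)|\geq|\phi(y)|-C\delta$. Therefore, at $y$,
$$
\sum_i|\nabla u_i|^2\leq\frac12\sum_{\pm,i}|\nabla f_{q_{\pm i}}-\nabla F|^2=n\big(2F-|\nabla F|^2\big)\leq n+C\delta\, .
$$
So the Jacobian of $u$ is at most $1+C\delta$.

If $A_0$ is large, Theorem \ref{t:strainer} provides an open embedding $w$ of $B_5(x)$ whose image contains $\overline{B}_4(0)$ and which, after composition with an isometry, satisfies $|w-\phi|\leq\frac1{10}$. By Brouwer's theorem for $u\circ w^{-1}$, the image of $u$ contains $B_3(0)$. Hence $u(B_t(x))\supset B_{t-C\delta}(0)$ for $t=1,2$. By the area formula, $u_*(\Vol|_{B_t(x)})$ is at least $1-C\delta$ times Lebesgue measure on $B_{t-C\delta}(0)$. Its total mass is at most $\omega_nt^n+C\delta$, so it differs from Lebesgue measure on $B_t(0)$ by at most $C\delta$ in total variation. Since $|u-\phi|\leq C\delta$, both assertions follow.
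\end{proof}

\section{Smoothing at a single scale}\label{s:smooth}

In this section we replace a regular ball, viewed at scale $r$, by a smooth Riemannian metric, with all errors linear in the local flatness. We first construct the metric. We then estimate the Hessians of the smoothed distance functions. Finally, we show that the scalar curvature of this metric computes the volume deviation of $X$ at larger scales.

\subsection{The smoothed metric}

Let $\Omega$ be an $\eps$-regular ball, with $\eps\leq\eps(n)$ small. We identify $\Omega$ with an open subset of $\R^n$; balls with centers in $\Omega$ still refer to $d$. Put $A=100A_0$, fix $r>0$, and write
\begin{equation}
h(y)=\delta(y,Ar)\, .
\end{equation}
We only consider points $y$ for which $B_{Ar}(y)$ lies in $\Omega$. Thus $\kappa r^2\leq h\leq C\eps$.

Fix a smooth nonincreasing function $k:\R\to[0,\infty)$ which is constant on $(-\infty,\frac14]$, vanishes on $[1,\infty)$, and satisfies $\int_{\R^n}k(|a|^2)\,da=1$. Let $k_r(a)=r^{-n}k(|a|^2/r^2)$. We define
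\begin{align*}
g_{ij}(y)&=-\frac12\iint d^2(z,w)\,\partial_ik_r(y-z)\,\partial_jk_r(y-w)\,dz\,dw\, ,\\
D(y,x)&=\int d^2(z,x)\,k_r(y-z)\,dz-\frac12\iint d^2(z,w)\,k_r(y-z)\,k_r(y-w)\,dz\,dw\, .
\end{align*}
Both are smooth in $y$, and $D(y,x)>r^2$ if $d(y,x)\geq4r$. Let $\pi(x)$ be the minimum point of $D(\cdot,x)$ on $\overline B_r(x)$. For a Lipschitz function $f$, put
$$
\hat f(y)=\frac{\int f(x)\,k(D(y,x)/r^2)\,d\Vol(x)}{\int k(D(y,x)/r^2)\,d\Vol(x)}\, .
$$

\begin{lemma}[Smoothing Lemma]\label{l:smooth}
Let $B_t(x_0)$ lie in $\Omega$, with $t\geq Ar$, and let $\phi$ be a $(\bar\delta r/t)$-chart on it, with $\bar\delta\leq c(n)$. Then $\Phi=\phi*k_r$ is a smooth coordinate system on $B_{t/2}(x_0)$ with $|\Phi-\phi|\leq r/10$. The map $\pi$ is well defined and continuous there, and in the coordinates $\Phi$ we have
\begin{align}
|\partial^m(g-g_{\mathrm{Euc}})|&\leq C\bar\delta r^{-m}\qquad\quad(0\leq m\leq3)\, ,\label{e:s1}\\
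|\Phi\circ\pi-\phi|&\leq C\bar\delta r\, ,\label{e:s2}\\
|\partial^m(\hat f-\tilde f*k_r)|&\leq C\Lambda\bar\delta r^{1-m}\qquad(0\leq m\leq2)\, .\label{e:s3}
\end{align}
Here $f$ is $\Lambda$-Lipschitz on $B_t(x_0)$, and $\tilde f(a)=\inf_x\big(f(x)+\Lambda|a-\phi(x)|\big)$.
\end{lemma}

\begin{proof}
On each ball of radius $20r$, the map $\phi$ distorts the original coordinate distance by at most $C(\eps+\bar\delta)r$. So it is close to a Euclidean isometry at scale $r$, and $\Phi$ is close to the same isometry in $C^5$ at scale $r$. Hence $|\Phi-\phi|\leq r/10$, and $\Phi$ is an embedding on balls of radius $10r$. Together these facts imply that $\Phi$ is injective. Passing to the coordinates $\Phi$ changes scale invariant norms by bounded factors.

If $d^2(z,w)$ is replaced by $|\phi(z)-\phi(w)|^2$ in the definitions, then $g$ becomes exactly $\Phi^*g_{\mathrm{Euc}}$, because $\int\partial_ik_r=0$. Likewise, $D(y,x)$ becomes exactly $|\Phi(y)-\phi(x)|^2$. For $d(z,w)\leq20r$ the replacement changes $d^2$ by at most $C\bar\delta r^2$. Since all derivatives fall on the kernels, we obtain (\ref{e:s1}), and also, with $a=\Phi(y)$ and $d(y,x)\leq10r$,
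\begin{equation}\label{e:D}
\big|\partial_a^m\big(D(y,x)-|a-\phi(x)|^2\big)\big|\leq C\bar\delta r^{2-m}\qquad(0\leq m\leq2)\, .
\end{equation}
Thus $D(\cdot,x)$ is strictly convex in $a$. Its minimum point is unique and interior, and the vanishing of the gradient there gives (\ref{e:s2}).

For (\ref{e:s3}), note that $\tilde f$ is $\Lambda$-Lipschitz and $|\tilde f\circ\phi-f|\leq\Lambda\bar\delta r$. Subtract a constant, so that $|f|\leq C\Lambda r$ near the point in question. In the numerator and the denominator of $\hat f$, and in their derivatives, we replace $D$ by $|a-\phi(x)|^2$ using (\ref{e:D}), then $f$ by $\tilde f\circ\phi$, and then $\phi_*\Vol$ by Lebesgue measure using Lemma \ref{l:lin}(b). Each replacement contributes an error of the stated size.
\end{proof}

In particular $g$ is a Riemannian metric, and its lengths and volumes are comparable to those of $X$. Applying the lemma to a $2h(y)$-chart on $B_{Ar}(y)$, together with Lemma \ref{l:lin}(b), we find that on $B_{10r}(y)$
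\begin{align}
r^2|\Rm_g|+r^3|\nabla\Rm_g|&\leq Ch(y)\, ,\label{e:curv}\\
|d(x,x')-d_g(\pi x,\pi x')|&\leq Ch(y)\,r\, ,\label{e:dist}\\
\Big|\int\psi\circ\pi\,d\Vol-\int\psi\,d\vol_g\Big|&\leq Ch(y)\,r^{n+1}\Lip\psi\qquad(\supp\psi\subset B_{10r}(y))\, .\label{e:meas}
\end{align}
Moreover, every point of $B_{10r}(y)$ lies within $Ch(y)r$ of the image of $\pi$. On balls of radius $5r$ we are free to move the center $y$ by $r$. There we may therefore replace $h(y)$ by its mean over an $r$-ball.

\subsection{Hessians of distance functions}

For $q\in X$ we put $P_q=g-\nabla^2\hat f_q$.

\begin{lemma}[Hessian Lemma]\label{l:hess}
Suppose $Ar\leq1\leq\Lambda$, $\kappa\Lambda^2\leq1$ and $d(q,y)\leq\Lambda$. Then at $y$, with $C=C(n,\Lambda)$,
\begin{equation}
P_q\geq-C\Big(\frac hr+\kappa\Big)g\, ,\qquad
|P_q|\leq Cr^{-n}|\fm_q|(B_{2r}(y))+C\Big(\frac hr+\kappa\Big)\, .
\end{equation}
\end{lemma}

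\begin{proof}
Write $h=h(y)$ and $f=f_q$, and take a $2h$-chart $\phi$ on $B_{Ar}(y)$. Let $z_t$, $0\leq t\leq1$, be a minimizing geodesic with endpoints in $B_{5r}(y)$, and put $a_t=(1-t)\phi(z_0)+t\phi(z_1)$. For every $w\in B_{50r}(y)$, semiconcavity of $f_w$ gives
$$
|\phi(z_t)-\phi(w)|^2\geq|a_t-\phi(w)|^2-Chr^2\, .
$$
The vector $b=\phi(z_t)-a_t$ has $|b|\leq20r$. If $b\neq0$, choose $w$ with $\phi(w)=a_t+20rb/|b|+O(hr)$. We get $|b|(40r-|b|)\leq Chr^2$, so $|b|\leq Chr$.

Semiconcavity of $f$ now shows that $\tilde f-\frac12|a|^2$ satisfies the concavity inequality on $B_{4r}(0)$ up to an additive error $C(hr+\kappa r^2)$. By the Hyers--Ulam theorem \cite{HU}, it differs from a concave function by at most a dimensional multiple of this error. Hence $\partial^2(\tilde f*k_r)\leq1+C(h/r+\kappa)$ on $B_r(0)$. With (\ref{e:s1}) and (\ref{e:s3}) this proves the first inequality.

For the second it now suffices to estimate the trace. Choose $x$ with $|\phi(x)-\Phi(y)|\leq Chr$. With $k,k',k''$ evaluated at $d_x^2/r^2$, put
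$$
\psi=r^{-n}k\, ,\qquad H=r^{-n}\Big(\frac{2nk'}{r^2}+\frac{4d_x^2k''}{r^4}\Big)\, ,\qquad\psi_1=2r^{-n-2}k'\cdot(f-f(x))\, .
$$
In Euclidean space $H$ would be $\Delta k_r$. So (\ref{e:s1}), (\ref{e:s3}) and Lemma \ref{l:lin}(b) give
$$
\tr P_q(y)=n-\int(f-f(x))H\,d\Vol+O(h/r)\, ,\qquad\int\psi\,d\Vol=1+O(h)\, .
$$
On the other hand, using $|\nabla f_x|=d_x$ we compute
$$
\fm_x(\psi_1)=\int(f-f(x))H\,d\Vol+\fm_q(\psi)-n\int\psi\,d\Vol\, .
$$
By (\ref{e:mass}) and Lemma \ref{l:lin}(b) we have $|\fm_x|(B_r(x))\leq Chr^n$, so $|\fm_x(\psi_1)|\leq Ch/r$. We conclude that $\tr P_q(y)=\fm_q(\psi)+O(h/r)$.
\end{proof}

\subsection{Volume deviation and scalar curvature}

Consider the smoothed deviation
$$
w_R(x)=1-R^{-n}\int k(d_x^2/R^2)\,d\Vol\, .
$$
It is an average of $v_t(x)$ over $t\in[R/2,R]$. By monotonicity and Lemma \ref{l:lin}(a), for $\kappa R^2\leq 1$,
\begin{equation}\label{e:w}
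\delta(x,R/100)\leq C\big(w_R(x)+C\kappa R^2\big)\, .
\end{equation}

\begin{lemma}[Scalar Curvature Lemma]\label{l:scal}
There are $c_0(n)>0$ and $C(n)<\infty$, and for every $L\geq A$ there is $\tau(n,L)>0$, with the following property. Let $R=Lr$, and let $\chi\geq0$ be a compactly supported Lipschitz function. Suppose that for all $x\in\supp\chi$ the ball $B_{40R}(x)$ lies in $\Omega$ and $\delta(x,40R)\leq\tau$. Then
\begin{equation}
\Big|\int\chi w_R\,d\Vol-c_0R^2\int\chi\,\Sc_g\,d\vol_g\Big|\leq C\int\big(\chi+L^2R\chi^*\big)h\,d\Vol\, ,
\end{equation}
where $\chi^*(y)$ is the Lipschitz constant of $\chi$ on $B_{10R}(y)$.
\end{lemma}

\begin{proof}
Let $x\in T_R(\supp\chi)$. Take a $C\tau$-chart $\phi$ on $B_{20R}(x)$, and apply Lemma \ref{l:smooth} with $\bar\delta=CL\tau$. If $\tau$ is small, then in the coordinates $\Phi$ the metric $g$ is as close as we like to $g_{\mathrm{Euc}}$ in $C^3$ at scale $R$. In particular, its injectivity radius on $B_R(x)$ exceeds $2R$. Also, minimizing geodesics of $g$ and of $X$ with endpoints in $B_{3R}(x)$ stay within $r$ of straight segments, when read in $\Phi$ and $\phi$ respectively. Put
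$$
I(x)=\frac1R\int_{B_{4R}(x)}\frac{h(z)}{(r+d(x,z))^{n-1}}\,d\Vol(z)\, .
$$
The kernel has integral at most $C$ in each variable, so
\begin{equation}\label{e:I}
\int\chi I\,d\Vol\leq C\int(\chi+R\chi^*)h\,d\Vol\, .
\end{equation}
By (\ref{e:curv}), the supremum of $r^2|\Rm|+r^3|\nabla\Rm|$ on $B_{3R}(x)$ is at most $C_L\min\{\tau,I(x)\}$.

\smallskip
\noindent{\bf Step 1: from $X$ to $g$.}
Let $z\in B_{2R}(x)$, and let $U_z$ be the set of points whose $\phi$-image is within $5r$ of the segment $[0,\phi(z)]$. Cut a minimizing $X$-geodesic from $x$ to $z$ into the least possible number of equal pieces of length at most $r$. Applying (\ref{e:dist}) to each piece bounds $d_g-d$ from above. Doing the same with the minimizing $g$-geodesic from $\pi x$ to $\pi z$ bounds $d-d_g$. Thus
$$
|d(x,z)-d_g(\pi x,\pi z)|\leq Cr^{1-n}\int_{U_z}h\,d\Vol\, .
$$
A given point $z'$ belongs to $U_z$ only for a set of $z$ of volume at most $CR^nr^{n-1}(r+d(x,z'))^{1-n}$. Hence replacing $d(x,z)$ by $d_g(\pi x,\pi z)$ in the definition of $w_R(x)$ causes an error at most $CI(x)$. By (\ref{e:meas}) and a partition of unity at scale $r$, replacing $\pi_*\Vol$ by $\vol_g$ causes a further error at most $CR^{-n}\int_{B_{4R}(x)}h\leq CI(x)$. If $w_R^g$ denotes the smoothed deviation of $g$, we obtain
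$$
|w_R(x)-w_R^g(\pi x)|\leq CI(x)\, .
$$

\smallskip
\noindent{\bf Step 2: linearization.}
Let $\gamma_\theta$ be the $g$-geodesic with unit initial vector $\theta$. By the Jacobi equation, the volume density in normal coordinates at $t\theta$, $t\leq R$, is
$$
1-\int_0^t\frac{s(t-s)}t\,\Ric(\dot\gamma_\theta(s),\dot\gamma_\theta(s))\,ds+O\big(R^4\sup|\Rm|^2\big)\, .
$$
The last term is at most $C_L\tau I(x)\leq I(x)$. Put $K(s)=\int_s^1k(t^2)\,s(t-s)\,t^{n-2}dt$ and
$$
\ell(y)=R\int_{|\theta|=1}\int_0^RK(s/R)\,\Ric(\dot\gamma_\theta(s),\dot\gamma_\theta(s))\,ds\,d\theta\, ,
$$
where $\theta$ ranges over the unit sphere at $y$. Then $|w_R(x)-\ell(\pi x)|\leq CI(x)$. Moreover, on $B_{10r}(x)$ estimate (\ref{e:curv}) gives $|\ell|\leq CL^2I(x)$ and $r|\nabla\ell|\leq C_LI(x)$.

\smallskip
\noindent{\bf Step 3: averaging.}
By (\ref{e:I}), it remains to evaluate $\int\chi\cdot(\ell\circ\pi)\,d\Vol$. Since $d(x,\pi x)\leq r$, replacing $\chi$ by $\chi\circ\pi$ costs at most $CL^2r\int\chi^*h$. Next we replace $\int(\chi\ell)\circ\pi\,d\Vol$ by $\int\chi\ell\,d\vol_g$. By (\ref{e:meas}), a partition of unity and $h\leq CL\tau$, this costs at most $C_L\tau\int(\chi+R\chi^*)h$, which is admissible for small $\tau$. Finally, the geodesic flow of $g$ preserves the Liouville measure, so
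$$
\int\chi\ell\,d\vol_g=R\int_0^RK(s/R)\int\!\!\int_{|\theta|=1}\chi(\gamma_\theta(-s))\,\Ric(\theta,\theta)\,d\theta\,d\vol_g\,ds\, .
$$
Replacing $\chi(\gamma_\theta(-s))$ by $\chi(\gamma_\theta(0))$ costs at most $CR^3\int\chi^*|\Rm|\leq CL^2R\int\chi^*h$. What remains is $c_0R^2\int\chi\,\Sc_g$, with $c_0=\omega_n\int_0^1K$.
\end{proof}

\section{The Bochner formula and $\eps$-regularity}

We now prove Theorem \ref{t:reg}. For a symmetric tensor $P$, let $Q(P)=(\tr P)^2-|P|^2$. If $P,P'\geq0$, then $Q(P+P')\geq Q(P)$. Applying this to $P+eg$ and $P'+eg$, we see that for $e\geq0$
\begin{equation}\label{e:Q}
Q(P)\leq Q(P+P')+Ce\,(|P|+|P'|+e)\qquad\text{if }\ P,P'\geq-eg\, .
\end{equation}
Suppose that $u$ is smooth and $\nabla^2u=\lambda g-P$ with $\lambda$ constant. Then $\operatorname{div}((\tr P)g-P)=\Ric(\nabla u,\cdot)$. Pairing with $\chi\nabla u$, where $\chi\geq0$ has compact support, gives the Bochner formula in the form
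\begin{equation}\label{e:boch}
\Big|\int\chi\,\Ric(\nabla u,\nabla u)-\int\chi\,Q(P)\Big|\leq C\int\big(|\lambda|\chi+|\nabla\chi||\nabla u|\big)|P|\, .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:reg}]
We will choose a large $L$, then a small $\sigma$, and then $\eps_0\leq\sigma^2$. We write $\Psi$ for quantities that depend only on $n$ and $\sigma$ and tend to $0$ with $\sigma$. Rescale so that $s=A$, let $\Omega=B_A(x)$ with $x$ at the origin of the coordinates, and put $\delta_*=\delta(x,A)\geq\kappa$. We smooth at a scale $r$ with $R=Lr\leq\sigma/100$. By (\ref{e:restrict}),
\begin{equation}\label{e:crude}
rh\leq C\delta_*\qquad\text{on }B_1(x)\, .
\end{equation}

\smallskip
\noindent{\bf Step 1: opposite distance functions.}
Let $q_{\pm i}$ be the points with coordinates $\pm e_i$. Write $f_{\pm i}=f_{q_{\pm i}}$, $P_{\pm i}=P_{q_{\pm i}}$ and $F_i=f_i+f_{-i}$. On $B_{3\sigma}(x)$ we have $d_{q_i}=1+O(\sigma)$. So by Theorem \ref{t:strainer} the map $(f_1,\dots,f_n)$ is $(1+\Psi)$-bi-Lipschitz there. In a chart at scale $r$ it is then within $\Psi r$ of an isometry, and Lemma \ref{l:smooth} gives
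\begin{equation}\label{e:frame}
|\langle\nabla\hat f_i,\nabla\hat f_j\rangle-\delta_{ij}|\leq\Psi\qquad\text{on }B_{2\sigma}(x)\, .
\end{equation}
At a regular point $y\in B_{3\sigma}(x)$, inequality (\ref{e:hinge}) yields
$$
|\log_yq_i+\log_yq_{-i}|^2\leq2d^2(y,q_i)+2d^2(y,q_{-i})-d^2(q_i,q_{-i})+C\kappa\leq C\sigma^2\, .
$$
By semiconcavity and the first variation inequality, $f_q(z)\leq f_q(y)-\langle\log_yq,\log_yz\rangle+Cd^2(y,z)$ for $q=q_{\pm i}$. Hence $F_i$ is $C\sigma$-Lipschitz on $B_{3\sigma}(x)$. By Lemma \ref{l:smooth}, $|\nabla\hat F_i|+r|\nabla^2\hat F_i|\leq C\sigma$ on $B_{2\sigma}(x)$. Since $P_i+P_{-i}=2g-\nabla^2\hat F_i$, the lower bound of Lemma \ref{l:hess} implies
\begin{equation}\label{e:small}
|\nabla\hat F_i|\leq C\sigma\, ,\qquad|P_{\pm i}|\leq C\sigma/r\qquad\text{on }B_{2\sigma}(x)\, .
\end{equation}

\smallskip
\noindent{\bf Step 2: the total scalar curvature of $g$.}
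Let $0\leq\zeta\leq1$ be $\sigma^{-1}$-Lipschitz, equal to $1$ on $B_\sigma(x)$ and to $0$ outside $B_{2\sigma}(x)$. Put $\chi=\zeta^3$ and
$$
\cE=r^{-2}\int\chi h\,d\Vol\, .
$$
By (\ref{e:curv}) we have $\int\chi|\Rm|\leq C\cE$. Young's inequality gives
\begin{equation}\label{e:young}
r^{-1}(\chi+|\nabla\chi|)\leq\sigma r^{-2}\chi+C_\sigma r\, ,\qquad L^2R\chi^*\leq\chi+C_{\sigma,L}R^3\, .
\end{equation}
By (\ref{e:mass}) and Lemma \ref{l:lin}(b) we have $|\fm_{q_{\pm i}}|(B_2(q_{\pm i}))\leq C\delta_*$. Hence Lemma \ref{l:hess}, (\ref{e:young}) and (\ref{e:crude}) show that
\begin{equation}\label{e:linear}
\int(\chi+|\nabla\chi|)\,|P_{\pm i}|\leq C_\sigma\delta_*+C\sigma\cE\, .
\end{equation}
We now apply (\ref{e:boch}) to $\hat f_i$, then (\ref{e:Q}) with $e=C(h/r+\kappa)$, and then (\ref{e:boch}) to $\hat F_i$. By (\ref{e:small}) and (\ref{e:linear}), the error in each step is at most $\mathrm{Err}=C_\sigma\delta_*+C\sigma\cE$. Thus
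\begin{align*}
\int\chi\,\Ric(\nabla\hat f_i,\nabla\hat f_i)&\leq\int\chi\,Q(P_i)+\mathrm{Err}\leq\int\chi\,Q(P_i+P_{-i})+2\,\mathrm{Err}\\
&\leq\int\chi\,\Ric(\nabla\hat F_i,\nabla\hat F_i)+3\,\mathrm{Err}\leq C\sigma^2\cE+3\,\mathrm{Err}\, .
\end{align*}
Summing over $i$ and using (\ref{e:frame}), we obtain
\begin{equation}\label{e:scalbound}
\int\chi\,\Sc_g\,d\vol_g\leq C_\sigma\delta_*+\Psi\cE\, .
\end{equation}

\smallskip
\noindent{\bf Step 3: iteration.}
Put $\cF(t)=t^{-2}\int\chi\,\delta(\cdot,t)\,d\Vol$, so that $\cE=A^2\cF(Ar)$. If $\eps_0$ is small in terms of $L$, then Lemma \ref{l:scal} applies. Combining it with (\ref{e:w}), (\ref{e:scalbound}), (\ref{e:young}) and (\ref{e:crude}) gives
$$
\cF(R/100)\leq C_{\sigma,L}\,\delta_*+C\,(\Psi+L^{-2})\,\cF(Ar)\, .
$$
With $\gamma=100A/L$ and some $C_1=C_1(n)\geq1$, this reads
$$
\cF(t)\leq C_{\sigma,L}\,\delta_*+C_1(\Psi+\gamma^2)\,\cF(\gamma t)\qquad(0<t\leq10^{-4}\sigma)\, .
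$$
Choose $L$ so that $C_1\gamma\leq\frac14$, then $\sigma$ so that $\Psi\leq\gamma^2$, and then $\eps_0$. We get $\cF(t)\leq C\delta_*+\frac\gamma2\cF(\gamma t)$, and hence
$$
\cF(t)\leq2C\delta_*+2^{-m}\gamma^m\cF(\gamma^mt)\qquad(m=1,2,\dots)\, .
$$
By Theorem \ref{t:KLP} and Lemma \ref{l:lin}(a), $t\cF(t)$ stays bounded as $t\to0$. So the last term tends to zero as $m\to\infty$, and $\cF(t)\leq2C\delta_*$. This proves the theorem.
\end{proof}

\section{Curvature estimates near the singular set}\label{s:global}

In this section we prove Theorem \ref{t:main}. We first spread a measure $\mu$ of dimension $n-2$ over the quantitative singular set. Using cone-splitting, we then bound the flatness at the regularity scale by the $\mu$-integral of the drop of the volume ratio. Quantitative differentiation allows us to sum these bounds.

From now on $\kappa=1$ and $\Vol(B_1(p))\geq\nu$, and constants may also depend on $\nu$. Thus $\Vol(B_t(z))\geq ct^n$ for $z\in B_5(p)$ and $t\leq1$.

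\begin{definition}
The \emph{regularity scale} $\rho(x)$ is the supremum of all $s$ such that $B_s(x)$ is $\eps_0$-regular, or $0$ if there is no such $s$.
\end{definition}

The function $\rho$ is $1$-Lipschitz, positive at regular points, and at most $\sqrt{\eps_0}$. By Lemma \ref{l:lin}(a) and Theorem \ref{t:strainer}, there is $\eta_0=\eta_0(n)>0$ such that
\begin{equation}\label{e:rho}
\{\rho\leq\eta_0t\}\subset\cS_{2\eta_0,t}\qquad(0<t\leq\eta_0)\, .
\end{equation}

\subsection{A packing measure}

\begin{lemma}[Packing Measure]\label{l:mu}
There are constants $t_0,K,C$, depending only on $n$ and $\nu$, and a measure $\mu$ on $B_4(p)$ such that
\begin{align}
\mu(B_t(z))&\leq Ct^{n-2}\qquad(z\in X,\ t>0)\, ,\label{e:upper}\\
\mu(B_{8Kt}(z))&\geq\tfrac12t^{n-2}\qquad(z\in\cS_{\eta_0,t}\cap B_3(p),\ t\leq t_0)\, .\label{e:lower}
\end{align}
\end{lemma}

\begin{proof}
We first claim that there are $K_0,\eps,t_0$ such that $B_{K_0t}(z)$ is not $(n-1,\eps)$-splitting whenever $z\in\cS_{\eta_0,t}\cap B_3(p)$ and $t\leq2t_0$. Otherwise, take counterexamples with $K_0\to\infty$, $\eps K_0\to0$ and $t\to0$, and rescale them by $1/t$. A subsequence converges to a nonnegatively curved space with Euclidean volume growth and empty boundary which splits off $\R^{n-1}$. This space is $\R^n$, which contradicts volume convergence.

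By Theorem \ref{t:LN} and scaling, there is therefore $K\geq1$ with the following property. Let $z_i\in\cS_{\eta_0,t_i}\cap B_3(p)$ belong to a ball of radius $R\leq1$, with $t_i\leq\min\{2t_0,R/K\}$. If the balls $B_{Kt_i}(z_i)$ are disjoint, then
\begin{equation}\label{e:pack}
\sum t_i^{n-2}\leq CR^{n-2}\, .
\end{equation}

Start with $\mu=0$ and run through the dyadic numbers $t\in[2^{-m},2t_0]$ in increasing order. At scale $t$, as long as some $z\in\cS_{\eta_0,t}\cap B_3(p)$ has $\mu(B_{3Kt}(z))<\frac12t^{n-2}$, select the ball $B_t(z)$ and add to $\mu$ the mass $t^{n-2}$, spread uniformly over this ball. The balls selected at one scale are disjoint, so the process ends.

To prove (\ref{e:upper}), it suffices to consider a ball $B$ of radius $R\leq\frac12$. The scale $t$ contributes a density at most $Ct^{-2}$, so the scales $t>R/K$ contribute at most $CR^{n-2}$ to $\mu(B)$. Consider the selected balls with $t\leq R/K$ that meet $B$, and let $M$ be their total mass. Discard such a ball if its $K$-fold dilate meets the $K$-fold dilate of a later ball $B_t(z)$ of this family. The balls discarded because of $B_t(z)$ are contained in $B_{3Kt}(z)$, so their total mass is less than $\frac12t^{n-2}$. Thus we discard at most $M/2$. The remaining balls satisfy (\ref{e:pack}), and so $M\leq CR^{n-2}$.

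By construction, $\mu(B_{3Kt}(z))\geq\frac12t^{n-2}$ at all the dyadic scales considered. Since $\cS_{\eta_0,t}$ increases with $t$, a weak limit as $m\to\infty$ satisfies both estimates.
\end{proof}

\subsection{Cone-splitting with a linear error}

At points with $\rho(x)>0$ we put
$$
\alpha(x)=\delta\big(x,10^{-6}\rho(x)\big)\leq C\eps_0\, .
$$

\begin{lemma}[Cone-splitting Lemma]\label{l:cone}
For every $\theta>0$ there is $N=N(n,\nu,\theta)<\infty$ such that every $x\in B_2(p)$ with $\rho=\rho(x)>0$ satisfies
\begin{equation}\label{e:cone}
\alpha(x)\leq\theta\fint_{B_{\rho/2}(x)}\!\!\alpha\,d\Vol+N\rho^2+N\rho^{2-n}\Big(\mu(B_{\rho/2}(x))+\int_{B_{N\rho}(x)}\!\!\cW_{\rho/N,N\rho}\,d\mu\Big)\, .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $(X_i,x_i,\mu_i)$ violates (\ref{e:cone}) with $N=i$, and put $\alpha_i=\alpha(x_i)$. Rescale $X_i$ so that $\rho=10^6$, and rescale $\mu_i$ as a measure of dimension $n-2$. Then $\alpha_i=\delta(x_i,1)$, and for every fixed $\Lambda>1$ we have
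\begin{equation}\label{e:contra}
\kappa_i+\mu_i(B_{\rho/2}(x_i))+\int_{B_\Lambda(x_i)}\cW_{1/\Lambda,\Lambda}\,d\mu_i=o(\alpha_i)\, .
\end{equation}
If $y\in B_{10^4}(x_i)$ and $z\in B_{1/4}(y)$, then $\delta(y,\frac14)\leq C\alpha(z)$ by (\ref{e:restrict}). Averaging over $z$ and using the failure of (\ref{e:cone}), we get $\delta(y,\frac14)\leq C\alpha_i/\theta$. So Theorem \ref{t:reg} gives
\begin{equation}\label{e:quad}
\int_{B_{5000}(x_i)}\delta(\cdot,t)\,d\Vol\leq Ct^2\alpha_i\qquad(0<t\leq c)\, .
\end{equation}
Here and in the rest of the proof, constants may depend on $\theta$ and on the sequence, but not on $i$ or on the smoothing scales.

\smallskip
\noindent{\bf Step 1: the limit space.}
Along a subsequence, $(X_i,x_i,\mu_i)\to(Y,x_\infty,\mu_\infty)$, where $Y$ is $n$-dimensional, nonnegatively curved and without boundary. By (\ref{e:rho}) and (\ref{e:lower}), we have $\mu_\infty\neq0$, and the asymptotic volume ratio of $Y$ is at most $1-2\eta_0$. By (\ref{e:contra}), $Y$ is a metric cone about every point of $\supp\mu_\infty$.

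A cone with two distinct vertices splits off the line through them. Hence $Y=\R^j\times Y'$, where $Y'$ is a cone with a unique vertex $o$, and the set of vertices of $Y$ is $\Sigma=\R^j\times\{o\}$. Since $\Sigma$ carries a nonzero measure satisfying (\ref{e:upper}), we have $j\geq n-2$. The volume ratio excludes $j=n$, and the absence of boundary excludes $j=n-1$. So $Y'$ is the cone over a circle. On $\Sigma$ the volume ratio is at most $1-2\eta_0$ at all scales. Therefore (\ref{e:lower}) shows that $\supp\mu_\infty=\Sigma$. By (\ref{e:contra}), $\Sigma$ does not meet $B_{\rho/2}(x_\infty)$.

The latter ball is thus a flat manifold, and it inherits a $(1+\eps_0)$-bi-Lipschitz embedding into $\R^n$. So every loop at $x_\infty$ of length less than $\rho/10$ is contractible in $Y\setminus\Sigma$. It follows that $B_{\rho/40}(x_\infty)$ is isometric to a Euclidean ball. In particular,
\begin{equation}\label{e:flat}
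\delta(x_i,10^4)\to0\, .
\end{equation}

Choose $n-1$ affinely independent points of $\Sigma$. Small fixed balls about them have positive $\mu_\infty$-measure. By (\ref{e:contra}), Chebyshev's inequality and a diagonal argument, we find points $q_{0,i},\dots,q_{n-2,i}$ in the corresponding balls of $X_i$ with $\cW_{1/\Lambda,\Lambda}(q_{j,i})=o(\alpha_i)$ for every $\Lambda$. Along a subsequence they converge to vertices $q_j\in\Sigma$, which are still affinely independent. By (\ref{e:mass}),
\begin{equation}\label{e:mq}
|\fm_{q_{j,i}}|(B_{5000}(x_i))=o(\alpha_i)\, .
\end{equation}
In Euclidean coordinates on $B_{10^4}(x_\infty)$ we have $f_{q_j}(a)=\frac12|a-b_j|^2$. The points $b_j$ affinely span an $(n-2)$-plane at distance at least $\rho/2$ from the origin. Hence the $n-1$ gradients $a-b_j$ are uniformly linearly independent on this ball.

\smallskip
\noindent{\bf Step 2: the scalar curvature of the smoothing.}
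Fix a small $R>0$, and smooth $X_i$ at scale $r=R^2$, with $\Omega=B_{\rho/2}(x_i)$. Write $\xi_j=\nabla\hat f_{q_{j,i}}$ and $P_j=P_{q_{j,i}}$. By (\ref{e:flat}) and Lemma \ref{l:smooth}, as $i\to\infty$ the metric $g$ converges in $C^3$ to the Euclidean one on $B_{4000}(x_i)$, and $\xi_j\to a-b_j$ in $C^1$. So for large $i$ the fields $\xi_j$, the inverse $(G^{jk})$ of their Gram matrix, and their first derivatives are bounded independently of $R$.

The tensor $\Pi=\sum G^{jk}\xi_j\otimes\xi_k$ is the orthogonal projection onto a hyperplane. Since $g-\Pi$ has rank one, $(g-\Pi)^{ac}(g-\Pi)^{bd}\Rm_{abcd}=0$. Therefore
$$
\Sc=\sum_{j,k}G^{jk}(2g-\Pi)^{ac}\,\xi_j^b\,\Rm_{abcd}\,\xi_k^d\, .
$$
By the Ricci identity, $\Rm_{abcd}\,\xi_k^d$ equals $\nabla_a(P_k)_{bc}-\nabla_b(P_k)_{ac}$ up to sign. Let $0\leq\chi\leq1$ be $1$-Lipschitz, equal to $1$ on $B_{3000}(x_i)$ and supported in $B_{4000}(x_i)$. We integrate by parts and use Lemma \ref{l:hess}, (\ref{e:mq}) and (\ref{e:quad}). This gives
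$$
\Big|\int\chi\,\Sc\Big|\leq C\sum_k\int_{B_{4000}(x_i)}|P_k|\leq(Cr+o(1))\,\alpha_i\, .
$$

\smallskip
\noindent{\bf Step 3: the contradiction.}
By (\ref{e:flat}), Lemma \ref{l:scal} applies with $L=1/R$ when $i$ is large. By (\ref{e:quad}), its error term is at most $C(1+R^{-1})R^4\alpha_i$. With (\ref{e:w}) we obtain
\begin{equation}\label{e:cubic}
\int_{B_{3000}(x_i)}\delta(\cdot,R/100)\,d\Vol\leq\big(CR^3+o(1)\big)\,\alpha_i\, .
\end{equation}
We apply Lemma \ref{l:scal} once more, now with smoothing scale $R/(100A)$, outer scale $200$, and a $1$-Lipschitz cutoff $\chi_1$ which equals $1$ on $B_1(x_i)$ and vanishes outside $B_2(x_i)$. Using also (\ref{e:restrict}), (\ref{e:w}) and (\ref{e:curv}), we find
$$
\alpha_i\leq C\int\chi_1w_{200}\,d\Vol+C\kappa_i\leq CR^{-2}\int_{B_{3000}(x_i)}\delta(\cdot,R/100)\,d\Vol+C\kappa_i\, .
$$
By (\ref{e:cubic}) and (\ref{e:contra}), the right side is at most $(CR+o(1))\alpha_i$. Since $\alpha_i>0$ and $C$ does not depend on $R$, this is a contradiction for small $R$.
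\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:lin}(b) we have $|v_r|\leq C\delta(\cdot,A_0r)$. Both $v_r$ and $\delta(\cdot,r)$ are bounded for $r\leq 1$. So it suffices to estimate $\int\delta(\cdot,r)$ for small $r$. Put
$$
\omega=(2-d_p)_+^2\,\max\{\rho,r\}^{-2}\, ,\qquad J=\int\omega\,\alpha\,d\Vol<\infty\, .
$$
We claim that $J\leq C$. To see this we multiply (\ref{e:cone}) by $\omega$ and integrate, treating the four terms in turn.

If $z\in B_{\rho(x)/2}(x)$, then $\rho(z)$ and $\rho(x)$ are comparable, $x\in B_{\rho(z)}(z)$, and $\omega(x)\leq C(n)(\omega(z)+1)$. Also $\Vol(B_{\rho(x)/2}(x))\geq c(n)\rho(x)^n$. By Fubini's theorem, the first term contributes at most $C(n)\theta(J+1)$. We fix $\theta$ so that this is at most $\frac12(J+1)$. This also fixes $N$. Since $\omega\leq4\rho^{-2}$, the second term contributes at most $C$. The third contributes at most $C\mu(X)\leq C$, by the same use of Fubini's theorem.

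For the last term we decompose $B_2(p)$ into the sets $\{2^{-j-1}<\rho\leq2^{-j}\}$, $j\geq0$. Fubini's theorem bounds its contribution by
$$
C\int\sum_{j\geq0}\cW_{2^{-j-1}/N,\,2^{-j}N}(y)\,d\mu(y)\, .
$$
For each $y$ the function $\vartheta_t(y)$ is monotone in $t$ with values in $[0,1]$, and the intervals $[2^{-j-1}/N,2^{-j}N]$ have overlap at most $C(N)$. So the sum is at most $C(N)$. This is the quantitative differentiation step. Altogether $J\leq\frac12J+C$, which proves the claim.

Now let $K_1=K_1(n)$ be large. If $x\in B_1(p)$ and $\rho(x)\leq K_1r$, then $\mu(B_{Cr}(x))\geq cr^{n-2}$ by (\ref{e:rho}) and (\ref{e:lower}). Hence
\begin{equation}\label{e:bad}
\Vol\big(B_1(p)\cap\{\rho\leq K_1r\}\big)\leq Cr^{2-n}\int\mu(B_{Cr}(x))\,d\Vol(x)\leq Cr^2\, .
\end{equation}
If instead $\rho(x)>K_1r/2$, then Theorem \ref{t:reg} gives
$$
\fint_{B_{c\rho(x)}(x)}\delta(\cdot,r)\,d\Vol\leq Cr^2\rho(x)^{-2}\alpha(x)\, .
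$$
We integrate this over $B_{3/2}(p)\cap\{\rho>K_1r/2\}$. Since $\rho$ is $1$-Lipschitz, Fubini's theorem yields
$$
\int_{B_1(p)\cap\{\rho>K_1r\}}\delta(\cdot,r)\,d\Vol\leq Cr^2J\leq Cr^2\, .
$$
Together with (\ref{e:bad}) this proves (\ref{e:main}).
\end{proof}

\section{Estimates for singular sets and geodesics}

\begin{proof}[Proof of Corollary \ref{c:sing}]
We may assume $2A_0r\leq1$. By Lemma \ref{l:lin}(b) and (\ref{e:restrict}),
$$
T_r(\cS_{\eta,r})\subset\{\delta(\cdot,2A_0r)\geq c\eta\}\, .
$$
Integrating the volumes of these sets in $\eta$ and applying Theorem \ref{t:main} gives (\ref{e:layer}). The integrand in (\ref{e:layer}) is nonincreasing in $\eta$, which gives the bound $C\eta^{-1}r^2$.

For $s<1$, the set $Z_\eta=\{\vartheta_0\leq1-\eta\}\cap B_s(p)$ is contained in $\cS_{\eta,r}$ for all $r$. Comparing with maximal $r$-separated subsets of $Z_\eta$, we get
$$
\cH^{n-2}(Z_\eta)\leq C\liminf_{r\to0}\,r^{-2}\,\Vol\big(T_r(\cS_{\eta,r})\cap B_1(p)\big)\, .
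$$
Fatou's lemma and (\ref{e:layer}) give $\int_0^1\cH^{n-2}(Z_\eta)\,d\eta\leq C$. Letting $s\to1$ proves (\ref{e:angle}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:geo}]
We may assume $r\leq\frac12$. For a regular point $x$, let $m(x)$ be the measure of the set of unit vectors at $x$ with $\mathrm{cut}(\xi)<r$. The set $\log_xB_{2r}(x)$ omits the points $t\xi$ for such $\xi$ and $r\leq t<2r$. By (\ref{e:hinge}),
$$
\Vol(B_{2r}(x))\leq(1+Cr^2)\big(\omega_n(2r)^n-c\,m(x)r^n\big)\, .
$$
Thus $m\leq C(|v_{2r}|+r^2)$, and the claim follows from Theorem \ref{t:main}.
\end{proof}

\end{document}
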